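\documentclass[12pt]{article}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newcommand{\rx}{\mathbb R}
\newcommand{\zx}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\dbl}[1]{\langle\!\langle #1\rangle\!\rangle}

\title{On long-range order in dissipative Josephson arrays}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider an array of superconducting grains on $\zx^d$ in which neighbouring grains are joined by a Josephson junction and an Ohmic resistor. It has been predicted since the 1980s that such an array orders for arbitrarily weak Josephson coupling as soon as the dimensionless shunt conductance $\alpha$ exceeds $1/d$. We prove this for $d\ge3$: for $\alpha>1/d$, all capacitances and every positive Josephson energy, there is long-range order in the ground state and at small positive temperatures. For $d=2$ we prove ground state order for $\alpha\ge1/2$, provided the grains have an arbitrarily weak Ohmic leak to the ground. The reservoirs are treated exactly and the Josephson energy is expanded to all orders. We show that neighbouring phases lock, so that the phase of one grain loses coherence more slowly than any power of time. By infrared bounds, such a slow decay forces long-range order in space.
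\end{abstract}

\section{Introduction and overview of results}

In an array of Josephson junctions the charging energy competes with the Josephson energy. If the latter is small, quantum fluctuations destroy the phase coherence even at zero temperature. Experiments on granular films \cite{Orr} suggested that the onset of superconductivity is instead governed by the normal resistance. Chakravarty, Ingold, Kivelson and Luther \cite{CIKL} and Fisher \cite{Fisher86,Fisher87} attributed this to dissipation. In the resulting picture, a hypercubic array whose junctions are shunted by a conductance $\alpha$, in units of $4e^2/h$, is superconducting for $\alpha>1/d$ {\it however small the Josephson energy is}. See also \cite{CIKZ,TTC} and the review \cite{FvdZ}.

This prediction rests on variational and perturbative renormalization group arguments. The rigorous results we know of concern other regimes. For rotor arrays without dissipation, infrared bounds give order when the Josephson energy is large \cite{PK,Woj}, and there is no order when it is small \cite{KP}. For one shunted junction, Schmid and Bulgadaev \cite{Schmid,Bul} predicted a dissipative transition whose location has recently been debated \cite{Masuki,Paris}. Related one-dimensional chains are analyzed in \cite{FZ,Garban}, away from the predicted threshold. We are not aware of a proof that shunt resistors order an array at weak Josephson coupling, for any value of $\alpha$. Such a proof, down to the predicted threshold, is the subject of this paper.

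Our expansion resembles the approach of Marcantoni and Merkli \cite{MM} to spatial decoherence. They keep the reservoir and its coupling exact and expand in a bounded system Hamiltonian. Each term then carries a Gaussian average of Weyl operators. These averages are positive definite kernels, and they turn into a projection at infinite coupling. The effect of the reservoir grows with the number of particles that are displaced together. We use a similar expansion in imaginary time and at finite coupling. Only the zero frequency modes then act as a projection, and the remaining Gaussian factors define a gas of charges, familiar for one junction from \cite{Schmid}. An analogous growth with size appears in our proof: a large cluster of locked grains feels a large friction.
\medskip

{\bf Overview of the main results.} Each grain $x$ of a torus $\Lambda$ of side $L$ carries a phase $\phi_x$. Neighbouring grains are coupled by a Josephson energy $V>0$ and a conductance $\alpha\ge0$, and each grain has a conductance $\alpha_0\ge0$ to the ground. The order parameter at inverse temperature $\beta$ is
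$$
\sigma(L,\beta)=\Big\langle\Big|\frac1{|\Lambda|}\sum_{x\in\Lambda}e^{i\phi_x}\Big|^2\Big\rangle .
$$
Let $R$ be the effective resistance between two neighbouring grains in the network of resistors alone. For $\alpha_0=0$ it equals $1/(d\alpha)$. Suppose that $d\ge3$, or that $d=2$ and $\alpha_0>0$. We show in Theorem \ref{thm:main} that
$$
R<1\quad\Longrightarrow\quad\liminf_{L\to\infty}\ \liminf_{\beta\to\infty}\ \sigma(L,\beta)>0\qquad\text{for every }V>0 .
$$
For $d\ge3$ the order persists at positive temperature. It also persists in inhomogeneous arrays (Corollary \ref{cor2}).

The proof goes through the autocorrelation $G(0,t)$ of $e^{i\phi_0}$ in imaginary time. Theorem \ref{thm:slow} says that $G(0,t)$ decays more slowly than any power of $t$ if $R<1$. Theorem \ref{thm:crit} says that, at low temperature,
$$
\sigma\ \ge\ \min_{0\le t\le\tau}G(0,t)-K\,\frac{\log\tau}{\tau}
$$
for every $\tau\ge2$. The constant $K$ is large when $V$ is small. This does no harm, because $\tau$ can be chosen after $V$. We do not treat the two-dimensional array with $\alpha_0=0$, nor the absence of order for $R>1$; see Section \ref{sec:scope}.

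\section{Model}

Let $\Lambda=(\zx/L\zx)^d$ with $d\ge2$ and $L\ge4$ even. For an edge $e=(x,y)$ we write $\nabla_e\phi=\phi_x-\phi_y$. The symbol of $\nabla^*\nabla$ is
$$
\varepsilon(k)=2\sum_{j=1}^d(1-\cos k_j),\qquad k\in(2\pi/L)\zx^d\cap(-\pi,\pi]^d .
$$
The system has the Hamiltonian $\frac12(p,\mathsf M^{-1}p)-V\sum_e\cos\nabla_e\phi$, where $p_x=-i\partial/\partial\phi_x$ and $\hbar=1$. The capacitance matrix is
$$
\mathsf M=M_0+M_1\nabla^*\nabla,\qquad M_0>0,\quad M_1\ge0 .
$$
Each resistor is an Ohmic bosonic reservoir, coupled linearly to $\nabla_e\phi$ or to $\phi_x$. Tracing out the reservoirs in the equilibrium state \cite{CL} gives a measure on $\beta$-periodic paths, which we take as the definition of the model. Put $\hat u(\omega)=\beta^{-1/2}\int_0^\beta e^{-i\omega t}u(t)dt$ for $\omega\in(2\pi/\beta)\zx$, and
\begin{equation}\label{form}
A(u,u)=\sum_\omega\Big[\Big(M_0\omega^2+\frac{\alpha_0|\omega|}{2\pi}\Big)\sum_x|\hat u_x(\omega)|^2+\Big(M_1\omega^2+\frac{\alpha|\omega|}{2\pi}\Big)\sum_e|\nabla_e\hat u(\omega)|^2\Big].
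\end{equation}
Under the reference expectation $E_A$, the modes $\omega\ne0$ of $\phi$ are Gaussian with formal density $e^{-A(\phi,\phi)/2}$. The time averages of the $\phi_x$ are independent of these modes and of each other, and uniform in $[0,2\pi)$. The paths are continuous. The equilibrium state is
\begin{equation}\label{state}
\av F=\frac{E_A[FW]}{Z},\qquad W=\exp\Big(V\sum_e\int_0^\beta\cos\nabla_e\phi(t)\,dt\Big),\qquad Z=E_A[W].
\end{equation}
It is invariant under a common rotation of all phases. We set
$$
G(x,t)=\av{\cos(\phi_x(t)-\phi_0(0))},\qquad \sigma(L,\beta)=\frac1{|\Lambda|}\sum_xG(x,0).
$$

{\bf Assumptions.}
\begin{itemize}
\item[\bf(A1)] Either $d\ge3$, or $d=2$ and $\alpha_0>0$.
\item[\bf(A2)] The effective resistance between neighbours satisfies
$$
R:=\frac1d\int_{[-\pi,\pi]^d}\frac{\varepsilon(k)}{\alpha_0+\alpha\varepsilon(k)}\,\frac{dk}{(2\pi)^d}<1 .
$$
\end{itemize}
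Together they imply that $(\alpha_0+\alpha\varepsilon(k))^{-1}$ is integrable. In other words, the resistance from a grain to the ground, or to infinity, is finite.
\medskip

\noindent{\bf Example 2.1.} For $\alpha_0=0$, condition (A2) reads $\alpha>1/d$. For $\alpha_0>0$ it holds whenever $\alpha\ge1/d$. For $\alpha=0$, which is the case of local damping considered in \cite{Wag}, it reads $\alpha_0>2$.

\section{Results}

\subsection{Long-range order at weak Josephson coupling}

\begin{thm}[\bf Long-range order]\label{thm:main}
Assume (A1) and (A2). For all $M_0>0$, $M_1\ge0$ and $V>0$ there are $c,\beta_0,L_0>0$ such that
$$
\sigma(L,\beta)\ge c
$$
for all even $L\ge L_0$ and all $\beta\ge\beta_0$ if $d\ge3$, respectively all $\beta\ge\beta_0\log L$ if $d=2$.
\end{thm}

By Example 2.1 we obtain the predicted threshold.

\begin{cor}\label{cor1}
Let $V>0$ be arbitrary.
\begin{itemize}
\item[\rm(i)] If $d\ge3$, $\alpha_0=0$ and $\alpha>1/d$, there is long-range order in the ground state and at all sufficiently small positive temperatures.
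\item[\rm(ii)] If $d=2$, $\alpha\ge1/2$ and $\alpha_0>0$, there is long-range order in the ground state.
\end{itemize}
\end{cor}

The proof uses the symmetries of the lattice, but the conclusion does not depend on them.

\begin{cor}[\bf Inhomogeneous arrays]\label{cor2}
Let the capacitances, conductances and Josephson energies depend on the site or edge. Suppose they are bounded below by constants $M_0,M_1,\alpha_0,\alpha,V$ as in Theorem \ref{thm:main}. Then its conclusion holds with the same $c,\beta_0,L_0$.
\end{cor}

\subsection{Slow loss of phase coherence}

\begin{thm}[\bf Coherence of one grain]\label{thm:slow}
Assume (A1), (A2) and $V>0$. For every $\eta>0$ there is a $c_\eta>0$ with the following property. For every $\tau\ge2$ there is an $L_0$ such that
$$
G(0,t)\ge c_\eta\,\tau^{-\eta},\qquad 0\le t\le\tau,\quad\beta\ge2\tau,\quad L\ge L_0 .
$$
\end{thm}

The statement fails for $V=0$, where $G(0,t)$ decays with a fixed power. For $V>0$, each finite cluster of grains behaves at long times as one object, and the resistance from a large cluster to the ground is small. To establish the locking we compare with a single junction. This is the model \eqref{state} for one path $\phi$, with
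\begin{equation}\label{one}
A(u,u)=\sum_\omega\Big(M\omega^2+\frac{a|\omega|}{2\pi}\Big)|\hat u(\omega)|^2,\qquad W=\exp\Big(V\int_0^\beta\cos\phi(t)\,dt\Big).
\end{equation}

\begin{prop}\label{prop:one}
Let $a>1$ and $M,V>0$. For every $\eta>0$ there is a $K_\eta$ such that in the model \eqref{one},
$$
\av{(\phi(t)-\phi(0))^2}\le\eta\log(2+t)+K_\eta,\qquad\beta\ge1,\quad0\le t\le\beta/2 .
$$
\end{prop}

This is a weak form of the superconducting side of the prediction in \cite{Schmid}. It is an auxiliary step here. As we know of no published proof, we give one in Section \ref{sec:one}.

\subsection{From coherence in time to order in space}

\begin{thm}[\bf Criterion for long-range order]\label{thm:crit}
Let $d\ge2$, $\alpha,\alpha_0\ge0$ and $V>0$. There is a constant $K=K(d,M_0,V)$ such that for all $2\le\tau\le\beta$,
\begin{equation}\label{crit}
\sigma(L,\beta)\ge\min_{0\le t\le\tau}G(0,t)-K\frac{\log\tau}\tau-\mathbf 1_{\{d=2\}}\,K\frac{\log L}\beta .
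\end{equation}
\end{thm}

This is a consequence of infrared bounds \cite{FSS,FILS}. For quantum systems they are usually combined with a bound on a local correlation that is effective at large coupling \cite{DLS,PK}. Here the local input is Theorem \ref{thm:slow}, used at a time $\tau$ that may be very long.

\subsection{Scope of the results}\label{sec:scope}

Two parts of the predicted phase diagram are not proved here. The first is the absence of order for $R>1$ and small $V$. So we reach the predicted threshold, but we do not show that it is optimal. The second is the case $d=2$, $\alpha_0=0$. There the junctions still lock for $\alpha>1/2$, and Theorem \ref{thm:crit} still holds. However, the resistance from a cluster to infinity diverges logarithmically, and our argument would need a rate in Proposition \ref{prop:one}. The proof of that proposition uses compactness, so the constants in Theorem \ref{thm:main} are not explicit.

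\section{Proofs}

We write $K$ for finite constants whose value may change from line to line.

\subsection{The expansion and correlation inequalities}

We use a setting that contains both \eqref{state} and \eqref{one}. There is a finite set of sites, each carrying a periodic path. The form $A$ is any quadratic form equivalent to $\sum_x\int(u_x')^2$, and $E_A$ is defined as in Section 2.

For a finite real signed measure $g$ on sites and times we write $\phi(g)=\int\phi\,dg$. We call $g$ {\it admissible} if its total mass at each site is an integer, and {\it neutral} if all these masses vanish. For neutral $f,f'$ let
$$
C(f,f')=E_A[\phi(f)\phi(f')],\qquad H(f)=\tfrac12C(f,f).
$$
Put $H(g)=+\infty$ if $g$ is not neutral. Then $E_A[e^{i\phi(g)}]=e^{-H(g)}$ for all admissible $g$.

The weight has the form $W=\exp\int\cos\phi(\rho)\,\nu(d\rho)$. Here $\nu$ is a finite positive measure on admissible $\rho$, namely on the $\delta_{(x,t)}-\delta_{(y,t)}$ for the array and on the $\delta_t$ for one junction. Let $\tilde\nu$ be the average of $\nu$ and its image under $\rho\mapsto-\rho$. Expanding $W$ gives, for admissible $g$,
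\begin{equation}\label{gas}
\Phi(g):=\av{e^{i\phi(g)}}=\frac1Z\sum_{n\ge0}\frac1{n!}\int\prod_{j=1}^n\tilde\nu(d\rho_j)\,e^{-H(\rho_1+\dots+\rho_n-g)}=:\frac1Z\int dq\ e^{-H(q-g)} .
\end{equation}
The series is dominated by that of $e^{\|\nu\|}$. Hence $\Phi(g)$ is continuous under pointwise convergence of $H$. Since the measure is even, $\Phi(g)=\av{\cos\phi(g)}$.

\begin{lem}\label{lem:corr}
Let $g$ be admissible and $f$ neutral.
\begin{itemize}
\item[\rm(a)] We have $0\le\Phi(g)\le1$, and $\Phi(g)$ is nondecreasing in $\nu$ and in the form $A$.
\item[\rm(b)] We have $\av{e^{\phi(f)}}\le e^{H(f)}$. The variance $\av{\phi(f)^2}$ is nonincreasing in $\nu$ and in $A$, and it is at most $C(f,f)$.
\item[\rm(c)] We have $\Phi(f)\ge\exp\big(-\frac12\av{\phi(f)^2}\big)$.
\end{itemize}
\end{lem}

Parts (a) and (b) go back to \cite{Ginibre,FP}. Part (c) is the analogue of an inequality for lattice Gaussians in \cite{RSD}.
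\medskip

{\bf Proof of Lemma \ref{lem:corr}.} Positivity of $\Phi$ is seen in \eqref{gas}. Let $\psi,\chi$ be independent reference fields for the form $2A$. Then $\phi=\psi+\chi$ and $\phi'=\psi-\chi$ are, modulo $2\pi$ at each site, independent reference fields for $A$. Moreover
$$
W(\phi)W(\phi')=\exp\Big(2\int\cos\psi(\rho)\cos\chi(\rho)\,\nu(d\rho)\Big).
$$
This is a positive definite kernel in $(\psi,\chi)$, being a sum of Schur powers of one. Let $\dbl{\cdot}$ be the expectation for two independent copies of the interacting model. It follows that $\dbl{F(\psi)F(\chi)}\ge0$ for real square integrable $F$. We have
$$
\cos\phi(g)-\cos\phi'(g)=-2\sin\psi(g)\sin\chi(g),\qquad\phi(f)^2-\phi'(f)^2=4\psi(f)\chi(f).
$$
Writing covariances in terms of the two copies, we obtain
$$
{\rm Cov}\big(\cos\phi(g),\cos\phi(\rho)\big)\ge0,\qquad{\rm Cov}\big(\cos\phi(g),\phi(f)^2\big)\le0 .
$$
The first inequality gives the monotonicity in $\nu$. The second holds for every $A$-continuous linear functional $f$, with $\phi(f)$ understood as a Gaussian variable. Replacing $A$ by $A+s\,f\otimes f$ multiplies the measure by $e^{-s\phi(f)^2/2}$, so it increases $\Phi(g)$. If $A'\ge A$, then $A'-A=\sum_jf_j\otimes f_j$ for a sequence of such functionals. The covariances of the partial sums decrease to that of $A'$. This proves (a).

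Next, $|E_A[e^{\phi(f)+i\phi(q)}]|=e^{H(f)}e^{-H(q)}$. Integrating over $q$ gives the first claim of (b). The others follow from (a) by expanding $\Phi(sf)$ at $s=0$.

The Cauchy--Schwarz inequality for the form $\dbl{F(\psi)F'(\chi)}$ yields
$$
\Phi(f/2)^4=\dbl{\cos\psi(f)}^2\le\dbl{\cos\psi(f)\cos\chi(f)}=\Phi(f).
$$
Thus $\Phi(f)\ge\Phi(2^{-n}f)^{4^n}$, and (c) follows as $n\to\infty$.\hfill\qed

\subsection{Proof of Theorem \ref{thm:crit}}

Put
$$
\Gamma_k(t)=\sum_xe^{-ik\cdot x}G(x,t),\qquad\widehat G(k,\omega)=\int_0^\beta e^{-i\omega t}\Gamma_k(t)\,dt\ge0 .
$$

\begin{lem}\label{lem:ir}
We have $\widehat G(k,\omega)\le\dfrac2{V\varepsilon(k)}$ for $k\ne0$, and $\widehat G(k,\omega)\le\dfrac2{M_0\omega^2}$ for $\omega\ne0$.
\end{lem}

{\bf Proof of Lemma \ref{lem:ir}.} We use the following bound of \cite{FSS,FILS}. Consider vector spins $\xi_x$ on an even torus, with a common a priori distribution and the Gibbs weight $\exp(-\frac12\sum_e\|\nabla_e\xi\|^2)$. Then
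$$
\Big\langle\Big|\sum_x(f_x,\xi_x)\Big|^2\Big\rangle\le(f,(\nabla^*\nabla)^{-1}f)\qquad\text{whenever }\sum_xf_x=0 .
$$
By finite-dimensional approximation this applies to spins with an additional bounded component in a Hilbert space.

Restrict the second term of \eqref{form} to $|\omega|\le n$. Take as a priori distribution the one-site reference measure defined by the first term. Let $\xi_x$ consist of the numbers $(M_1\omega^2+\alpha|\omega|/2\pi)^{1/2}\hat\phi_x(\omega)$, $0<|\omega|\le n$, and of $\sqrt V(\cos\phi_x,\sin\phi_x)\in L^2([0,\beta];\rx^2)$. The cosine and sine components each contribute at most $1/(V\varepsilon(k))$ to $\widehat G(k,\omega)$. By \eqref{gas} we may let $n\to\infty$. This is the first bound.

For the second, note that each spatial Fourier mode has a reference covariance of the form
$$
\frac1{b\omega^2+b'|\omega|}=\int_0^\infty\frac{\mu(dE)}{\omega^2+E^2},\qquad\mu(dE)=\frac{2b'}\pi\,\frac{dE}{b'^2+b^2E^2},
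$$
with $\mu=\delta_0/b$ if $b'=0$. Replace $\omega^2$ by $\omega^2+\delta^2$ on the right side, for all $\omega$ including $0$. This gives a superposition of periodic oscillator covariances, so the Gaussian measure is reflection positive under $t\mapsto-t$ \cite{GJ}. Multiplication by $W$ preserves this property. As $\delta\to0$, the variances of the time averages diverge, and by \eqref{gas} the correlations converge to $G$. Now
$$
\Gamma_k(t)=\av{S_k(t)\overline{S_k(0)}},\qquad S_k(t)=|\Lambda|^{-1/2}\sum_xe^{-ik\cdot x}e^{i\phi_x(t)} .
$$
Reflection positivity applied to $S_k(t)-S_k(s)$ gives $\Gamma_k(2t)+\Gamma_k(2s)\ge2\Gamma_k(t+s)$ for $s,t\in[0,\beta/2]$. So the continuous function $\Gamma_k$ is convex on $[0,\beta]$. It is also symmetric about $\beta/2$.

We bound its slope at $0$. The reference covariance in time is that of a Brownian loop with covariance matrix $\mathsf M^{-1}$, plus an even $C^1$ function. Therefore the increment $\theta=\phi(t)-\phi(0)$ has covariance $t\mathsf M^{-1}+o(t)$. Its covariance with $\phi(s)$ is $O(t)$, uniformly in $s$. Gaussian regression gives $\phi=\tilde\phi+O(|\theta|)$ uniformly, with $\tilde\phi$ independent of $\theta$. Inserting this in $W$ and in $S_k(t)-S_k(0)$, and using $\mathsf M\ge M_0$, we get
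$$
2\big(\Gamma_k(0)-\Gamma_k(t)\big)=\av{|S_k(t)-S_k(0)|^2}\le t/M_0+o(t).
$$
Hence the positive measure $\Gamma_k''$ has mass at most $1/M_0$ on $(0,\beta)$. Two integrations by parts give
$$
\widehat G(k,\omega)=\omega^{-2}\int_{(0,\beta)}(1-\cos\omega t)\,\Gamma_k''(dt)\le\frac2{M_0\omega^2}.
$$
This proves the lemma.\hfill\qed
\medskip

Let $F(\omega)=\tau^{-1}\int_0^\tau e^{i\omega t}dt$. Then $|F|\le1$ and $\beta^{-1}\sum_\omega|F(\omega)|^2=1/\tau$. We have
\begin{equation}\label{sumrule}
\min_{0\le t\le\tau}G(0,t)\le\frac1{\tau^2}\int_0^\tau\!\!\int_0^\tau G(0,t-s)\,dt\,ds=\frac1{|\Lambda|}\sum_kI_k,
\end{equation}
where $I_k=\beta^{-1}\sum_\omega|F(\omega)|^2\widehat G(k,\omega)$. The term $k=0$ is at most $\Gamma_0(0)/|\Lambda|=\sigma(L,\beta)$. For $k\ne0$, Lemma \ref{lem:ir} gives
$$
I_k\le\frac K{\tau|k|^2},\qquad I_k\le\frac K{\beta|k|^2}+\frac K\beta\sum_{\omega\ne0}\min\big(|k|^{-2},\omega^{-2}\big)\le\frac K{\beta|k|^2}+\frac K{|k|}.
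$$
If $d\ge3$, the first bound shows that the terms $k\ne0$ contribute at most $K/\tau$ to \eqref{sumrule}. If $d=2$, we use the first bound for $|k|>1/\tau$, which contributes at most $K\tau^{-1}\log\tau$. We use the second for $0<|k|\le1/\tau$, which contributes at most $K\beta^{-1}\log L+K/\tau$. This proves \eqref{crit}.\hfill\qed

\subsection{Proofs of Theorems \ref{thm:main} and \ref{thm:slow}}

{\bf Proof of Theorem \ref{thm:slow}.} {\it Step 1: locking of neighbours.} Fix an edge $e$. By Lemma \ref{lem:corr}(b), removing the Josephson energy from all other edges increases the variances of the increments of $\nabla_e\phi$. The path $\nabla_e\phi$ is then a one-site model with potential $V\cos$. The inverse reference variance of its mode $\omega\neq0$ is
$$
\min_{z:\ \nabla_ez=1}\Big[\omega^2(z,\mathsf Mz)+\frac{|\omega|}{2\pi}\big(z,(\alpha_0+\alpha\nabla^*\nabla)z\big)\Big]\ \ge\ \frac{M_0}2\omega^2+\frac{|\omega|}{2\pi R_L}.
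$$
Here we minimized the two terms separately, and
$$
R_L=\frac1{d|\Lambda|}\sum_{k\ne0}\frac{\varepsilon(k)}{\alpha_0+\alpha\varepsilon(k)}\longrightarrow R\qquad(L\to\infty).
$$
Fix $a\in(1,1/R)$. For large $L$, the form of this one-site model dominates \eqref{one} with $M=M_0/2$. Lemma \ref{lem:corr}(b) and Proposition \ref{prop:one} now give, for every $\eta'>0$,
\begin{equation}\label{lock}
\av{(\nabla_e\phi(t)-\nabla_e\phi(0))^2}\le\eta'\log(2+\tau)+K_{\eta'},\qquad0\le t\le\tau\le\beta/2 .
\end{equation}

{\it Step 2: motion of a cluster.} Let $\Lambda_n=\{0,\dots,n-1\}^d$, and put
$$
\bar\phi=n^{-d}\sum_{x\in\Lambda_n}\phi_x,\qquad\chi_n(k)=n^{-d}\sum_{x\in\Lambda_n}e^{ik\cdot x}.
$$
By Lemma \ref{lem:corr}(b), the variance of $\bar\phi(t)-\bar\phi(0)$ is at most its reference value
$$
\frac1{|\Lambda|}\sum_k|\chi_n(k)|^2\,\frac1\beta\sum_{\omega\ne0}\frac{2(1-\cos\omega t)}{(M_0+M_1\varepsilon(k))\omega^2+(\alpha_0+\alpha\varepsilon(k))|\omega|/2\pi}.
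$$
The term $k=0$ is at most $\tau/(M_0|\Lambda|)$. For $k\ne0$ we keep only the friction in the denominator if $|\omega|\le1$, and only $M_0\omega^2$ if $|\omega|>1$. For $L$ large, depending on $n$ and $\tau$, this gives
\begin{equation}\label{cluster}
\av{(\bar\phi(t)-\bar\phi(0))^2}\le K(r_n\log\tau+1),\qquad r_n=\int_{[-\pi,\pi]^d}\frac{|\chi_n(k)|^2\,dk}{\alpha_0+\alpha\varepsilon(k)},
\end{equation}
with $K$ independent of $n$. By (A1) and dominated convergence, $r_n\to0$ as $n\to\infty$.

{\it Step 3.} The difference $\phi_0-\bar\phi$ is an average of sums of at most $dn$ terms $\pm\nabla_e\phi$. So \eqref{lock} and \eqref{cluster} imply
$$
\av{(\phi_0(t)-\phi_0(0))^2}\le2(dn)^2\big(\eta'\log(2+\tau)+K_{\eta'}\big)+2K(r_n\log\tau+1).
$$
Given $\eta$, choose first $n$ and then $\eta'$ so that the right side is at most $2\eta\log\tau+K_\eta$. The theorem follows from Lemma \ref{lem:corr}(c).\hfill\qed
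\medskip

{\bf Proof of Theorem \ref{thm:main} and Corollary \ref{cor2}.} Apply Theorem \ref{thm:slow} with $\eta=1/2$. Fix $\tau$ so large that
$$
2c:=c_{1/2}\,\tau^{-1/2}-K\tau^{-1}\log\tau>0,
$$
with $K$ as in \eqref{crit}. Take $\beta_0\ge\max(2\tau,K/c)$. Then \eqref{crit} gives $\sigma\ge c$ in the stated range. For the corollary, note that $\sigma$ is an average of functions $\Phi(g)$. By Lemma \ref{lem:corr}(a) it is nondecreasing in every parameter.\hfill\qed

\subsection{Proof of Proposition \ref{prop:one}}\label{sec:one}

We rescale time to the circle $\mathbb T=\rx/2\pi\zx$ and write $u(x)=\sum_ku_ke^{ikx}$. Then \eqref{one} becomes
\begin{equation}\label{circle}
A(u,u)=aB(u,u)+\int m\,(u')^2,\qquad B(u,u')=\sum_k|k|u_{-k}u'_k,\qquad W=\exp\int v\cos\phi,
\end{equation}
where $m=2\pi M/\beta$ and $v=V\beta/2\pi$. (In $B(u,u')$ the symbol $u'$ is just a second function.) Note that $mv=MV$. We write $\Phi_{a,m,v}$ to display the parameters, and we identify a function $g$ with the measure $g\,dx$. By \eqref{gas}, $\Phi$ is smooth in $(a,m,v)$. By Lemma \ref{lem:corr}(a),
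$$
\partial_a\Phi\ge0,\qquad D\Phi:=(m\partial_m+v\partial_v)\Phi\ge0 .
$$

The proof has three ingredients. An entropy estimate shows that, for $a>1$, the phase averaged over a long time is biased towards $2\pi\zx$, uniformly in the other parameters. Monotonicity then produces a weaker model whose scaling limit is covariant under reparametrizations of time. Finally, covariance and bias together force this limit to be constant in time.

\subsubsection{An entropy estimate}

Let $p_s(x)=\frac1{2\pi}\sum_ke^{-|k|s}e^{ikx}$ be the Poisson kernel.

\begin{lem}\label{lem:bias}
For $a>1$ there is a $c(a)>0$ with the following property. For every $\lambda>0$ there is an $\epsilon>0$ such that
$$
\Phi_{a,m,v}(p_\ell)\ge c(a)\qquad\text{whenever}\quad mv=\lambda,\quad0<\ell\le1,\quad m\le\epsilon\ell .
$$
\end{lem}

It is essential that $c(a)$ does not depend on $\lambda$. The proof uses the fractional moment method for multiplicative chaos \cite{Kahane}.
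\medskip

{\bf Proof of Lemma \ref{lem:bias}.} Put $\Delta=1/a<1$ and $I=[-\ell,\ell]$, and assume $m\le\ell$. In this proof all constants depend only on $a$. The mode $k$ has reference variance $c_k=(a|k|+2\pi mk^2)^{-1}$. For $|x|\le2$ and $0\le s\le4$,
$$
2\sum_{k\ge1}c_ke^{-ks}\cos kx=2\Delta\log\frac1\delta+O(1),\qquad\delta=|x|+s+m .
$$
Indeed, each term with $k\le1/\delta$ differs from $\Delta/k$ by $O(\delta)$. The remaining sum is $O(1)$: use summation by parts if $|x|\ge\delta/3$, and sum absolute values otherwise.

Let $\xi_{x,s}=p_s(\cdot-x)-p_\ell$ for $s>0$, and $\xi_x=\xi_{x,0}=\delta_x-p_\ell$. For $x,y\in I$ and $s,s'\in[0,2\ell]$ it follows that
\begin{equation}\label{gram}
C(\xi_{x,s},\xi_{y,s'})=2\Delta\log\frac\ell{|x-y|+s+s'+m}+O(1).
\end{equation}

In \eqref{gas}, $q$ is now a finite sum of charges $\pm\delta_x$. Let $q^+$ be the set of positions of its positive charges. We have
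\begin{equation}\label{mecke}
\int dq\sum_{x\in q^+}F(x,q)=\frac v2\int dx\int dq\ F(x,q+\delta_x).
\end{equation}
Let $\E$ be the expectation for the probability measure $Z^{-1}e^{-H(q)}dq$. In the integral $Z\Phi(p_\ell)=\int dq\,e^{-H(q-p_\ell)}$ we insert the factor
$$
\sum_{x\in q^+\cap I}\frac{e^{-H(q-\delta_x)}}{\sum_{y\in q^+\cap I}e^{-H(q-\delta_y)}}\le1 .
$$
Applying \eqref{mecke} gives
\begin{equation}\label{lower}
\Phi(p_\ell)\ge\frac v2\int_I\E\Big[\frac1{\Sigma_x}\Big]dx,\qquad\Sigma_x=e^{C(q,\xi_x)+H(\xi_x)}+\sum_{y\in q^+\cap I}e^{C(\xi_x,\xi_y)}U_y,
\end{equation}
where $U_y=e^{C(q,\xi_y)-H(\xi_y)}$.

Let $\rho$ be neutral and let $J\subset I$ be an interval. Completing squares, and using \eqref{mecke} for the second line, we find
\begin{align}
\E\,e^{C(q,\rho)}&=e^{H(\rho)}\Phi(\rho)\le e^{H(\rho)},\label{b1}\\
\E\Big[e^{-C(q,\rho)}\sum_{y\in q^+\cap J}U_y\Big]&=\Phi(-p_\ell-\rho)\,\frac v2\int_Je^{H(\rho)-C(\xi_y,\rho)}dy .\label{b2}
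\end{align}
For $m\le s\le2\ell$ take $J_s=I\cap[x-s,x+s]$ and $\rho=\xi_{x,s}$. By \eqref{gram}, the quantity \eqref{b2} is at most $Kvs\,(s/\ell)^\Delta$. Let $\kappa=(1-\Delta)/2$. H\"older's inequality and \eqref{b1}, applied to $\kappa\rho/(1-\kappa)$, give
$$
\E\Big(\sum_{y\in q^+\cap J_s}U_y\Big)^\kappa\le K\big(vs\,(s/\ell)^\Delta\big)^\kappa\,(\ell/s)^{\Delta\kappa^2/(1-\kappa)} .
$$
Split the sum in \eqref{lower} according to the dyadic scales $s=2^{1-j}\ell\ge m$, $j\ge0$. We have $e^{C(\xi_x,\xi_y)}\le K(\ell/s)^{2\Delta}$ on $J_s\setminus J_{s/2}$, and also on all of $J_s$ for the smallest $s$. The first term of $\Sigma_x$ is estimated by \eqref{b1} and \eqref{gram}. Since $v\ell=\lambda\ell/m$, we obtain
$$
\E\Big(\frac{\Sigma_x}{v\ell}\Big)^\kappa\le K\sum_s\Big(\frac s\ell\Big)^{\kappa(1-\Delta-\kappa)/(1-\kappa)}+K\lambda^{-\kappa}\Big(\frac m\ell\Big)^{\kappa(1-\Delta-\Delta\kappa)} .
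$$
Both exponents are positive. So the sum is bounded by a constant $K_1(a)$, and the last term is at most $1$ if $m/\ell$ is small enough. Jensen's inequality in \eqref{lower} gives $\Phi(p_\ell)\ge(K_1+1)^{-1/\kappa}$.\hfill\qed

\subsubsection{Reparametrizations of time}

For a smooth function $w$ let $T_w(u)=B(u,w\,du/dx)$. For $w=e^{inx}$ we write $T_n$. The terms $k$ and $n-k$ cancel outside the range between $0$ and $n$, and we find
\begin{equation}\label{Tn}
T_n(u)=-i\sum_{0<k<n}k(n-k)\,u_{-k}u_{k-n}\quad(n\ge0),\qquad T_{-n}(u)=\overline{T_n(u)}
\end{equation}
for real $u$. In particular $T_w=\sum_nw_nT_n$ is a bounded quadratic form on $L^2$.

\begin{lem}\label{lem:ward}
Let $w$ and $g$ be smooth and real, with $\int g\in\zx$. Then
$$
\Big|\Big\langle e^{i\phi(g)}\big(-i\phi((wg)')-aT_w(\phi)\big)\Big\rangle\Big|\le\|w'\|_\infty\,D\Phi(g).
$$
\end{lem}

{\bf Proof of Lemma \ref{lem:ward}.} Let $f_s$ be the flow of the vector field $w$, and put $R_s(u)=B(u\circ f_s,u\circ f_s)-B(u,u)$. Douglas' formula reads
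$$
B(u,u)=\frac1{4\pi^2}\iint\frac{(u(x)-u(y))^2}{4\sin^2\frac{x-y}2}\,dx\,dy .
$$
With $h=f_s^{-1}$, it shows that
$$
R_s(u)=\frac1{4\pi^2}\iint(u(x)-u(y))^2\,\partial_x\partial_y\log\Big|\frac{\sin\frac12(h(x)-h(y))}{\sin\frac12(x-y)}\Big|\,dx\,dy .
$$
The kernel is smooth in $(x,y,s)$. So $R_s$ is a smooth family of bounded forms on $L^2$, with $R_0=0$ and $\partial_sR_s|_{s=0}=2T_w$.

We allow $m$ and $v$ in \eqref{circle} to be positive functions. The map $\phi\mapsto\phi\circ f_s$ takes the model with form $A+aR_s$ to the model with parameters $(a,m/f_s',vf_s')$. Hence, for small $s$,
\begin{equation}\label{cov}
\Phi_{a,\,m/f_s',\,vf_s'}(g)=\frac{\av{e^{i(\phi\circ f_s)(g)}\,e^{-aR_s(\phi)/2}}}{\av{e^{-aR_s(\phi)/2}}}.
\end{equation}
We may differentiate the right side at $s=0$, since $W$ is bounded and $\|\phi\|_{L^2}$ has Gaussian tails. By \eqref{Tn} and rotation invariance, $\av{T_w(\phi)}=0$. So the derivative is the expectation in the statement of the lemma.

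On the other hand, $b^{-1}\le f_s'\le b$ with $b=e^{|s|\|w'\|_\infty}$. By Lemma \ref{lem:corr}(a), the left side of \eqref{cov} lies between $\Phi_{a,m/b,v/b}(g)$ and $\Phi_{a,bm,bv}(g)$. This bounds its derivative by $\|w'\|_\infty D\Phi(g)$.\hfill\qed

\subsubsection{Rigidity}

Consider polynomials $P$ in variables $Y_k$, $k\ne0$, graded by $\deg Y_k=|k|$. For $Q\in\{0,1\}$ and $n\in\zx$ define
$$
\mathcal D_nP=\big(QnY_{-n}-aT_n(Y)\big)P+i\sum_{k\ne0,n}(k-n)Y_{k-n}\frac{\partial P}{\partial Y_k},
$$
where the first term is absent for $n=0$.

\begin{lem}\label{lem:rigid}
Let $a>1$. Let $\zeta$ and $Y_k=\overline{Y_{-k}}$ be random variables with $|\zeta|=1$ and all moments finite. Suppose that
\begin{equation}\label{constr}
\E\big[\zeta^Q(\mathcal D_n-(-1)^n\mathcal D_0)P(Y)\big]=0
\end{equation}
for $Q=0,1$, all $n\ne0$ and all $P$. Then $\E[\zeta P(Y)]=\E[\zeta]P(0)$ for all $P$, and $k\,\E|Y_k|^2$ does not depend on $k\ge1$.
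\end{lem}

The first claim is a version of the uniqueness of Ishibashi states \cite{Ishibashi}. Conformal boundary conditions for the free boson are discussed in \cite{Janik}, and are applied to one junction, at the physical level of rigour, in \cite{Paris}.
\medskip

{\bf Proof of Lemma \ref{lem:rigid}.} Let $Q=1$ and $n>0$. Introduce $y_k=i\sqrt{2a}\,kY_{-k}$ for $k\ge1$. By \eqref{Tn},
$$
i\mathcal D_n=L_{-n}+\mathcal R_n,\qquad L_{-n}=\frac{y_n}{\sqrt{2a}}+\frac12\sum_{0<k<n}y_ky_{n-k}+\sum_{k\ge1}k\,y_{k+n}\frac\partial{\partial y_k},
$$
where $\mathcal R_n=-\sum_{k\ge1,\,k\ne n}(k-n)Y_{k-n}\,\partial/\partial Y_k$. The operator $L_{-n}$ raises the degree by $n$, while $\mathcal R_n$ and $\mathcal D_0$ raise it by less than $n$.

The $L_{-n}$ are the operators of the oscillator representation of the Virasoro algebra on $\mathbb C[y_1,y_2,\dots]$. The central charge is $1$, and the polynomial $1$ has weight $h=1/(4a)$. By Kac's determinant formula, the Verma module of central charge $1$ and weight $h$ is irreducible unless $4h$ is the square of an integer \cite[Lectures 2 and 8]{KR}. Here $0<4h<1$, so the Verma module embeds in $\mathbb C[y_1,y_2,\dots]$. In each degree $j$, both spaces have as dimension the number of partitions of $j$. So the embedding is onto. Consequently, every homogeneous polynomial of degree $j>0$ in the $y_k$ can be written as $\sum_{n=1}^jL_{-n}P_n$, with $P_n$ homogeneous of degree $j-n$.

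It follows that every monomial containing some $Y_{-k}$, $k\ge1$, is a sum of polynomials $(\mathcal D_n-(-1)^n\mathcal D_0)P$, up to terms of lower degree. The operators $-i\mathcal D_{-n}$ give the same conclusion for monomials containing some $Y_k$. The functional $P\mapsto\E[\zeta P]-\E[\zeta]P(0)$ vanishes on constants. It also vanishes on each $(\mathcal D_n-(-1)^n\mathcal D_0)P$, by \eqref{constr} and because this polynomial is zero at $Y=0$. By induction on the degree it vanishes identically.

Now let $Q=0$, $n=1$ and $P=Y_kY_{-l}$ with $k,l\ge1$. Put $\Gamma_{k,l}=\E[Y_kY_{-l}]$. Since $T_1=0$, equation \eqref{constr} reads
$$
(k-1)\Gamma_{k-1,l}-(l+1)\Gamma_{k,l+1}+(k-l)\Gamma_{k,l}=0,
$$
where the first term is absent for $k=1$. Taking $l=k$ shows by induction that $\Gamma_{k,k+1}=0$, and hence $\Gamma_{k+1,k}=0$. Taking $l=k-1$ then gives $k\Gamma_{k,k}=(k-1)\Gamma_{k-1,k-1}$.\hfill\qed

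\subsubsection{The scaling limit}

To treat all $\beta$ uniformly we magnify an arc of length of order $\ell\le1$. Put $r=e^{-\ell}$ and define the M\"obius map $\gamma$ of $\mathbb T$ by
$$
e^{i\gamma(x)}=\frac{e^{ix}+r}{1+re^{ix}}.
$$
By Douglas' formula, $B$ is invariant under composition with $\gamma$. Let $Y=\phi\circ\gamma$, with Fourier coefficients $Y_k$. Define $g^\gamma$ by $\phi(g^\gamma)=Y(g)$. For $g=1/2\pi$ we have $g^\gamma=p_\ell$. For neutral $f$, Lemma \ref{lem:corr}(b) and the invariance of $B$ give
\begin{equation}\label{subg}
\av{e^{Y(f)}}\le\exp\Big(\frac{2\pi^2}a\sum_{k\ne0}\frac{|f_k|^2}{|k|}\Big).
\end{equation}

\begin{lem}\label{lem:limit}
Let $a>1$ and $\lambda>0$ be fixed, and let $mv=\lambda$. Then $\av{|Y_1|^2}\to0$ as $m/\ell\to0$, uniformly in $0<\ell\le1$.
\end{lem}

{\bf Proof of Lemma \ref{lem:limit}.} Take a sequence $(m_n,v_n,\ell_n)$ with $m_nv_n=\lambda$ and $m_n/\ell_n\to0$. It suffices to find a subsequence along which $\av{|Y_1|^2}\to0$.

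{\it Step 1: a weaker model.} Fix $a_1\in(1,a)$. By Lemma \ref{lem:bias} there are numbers $\theta_n\to\infty$, growing slowly enough, such that for large $n$,
$$
\Phi_{a_1,\,e^{-\theta_n}m_n,\,e^{-\theta_n}v_n}(p_{\ell_n})\ge c:=c(a_1).
$$
Consider the parameters $(a',e^{-t}m_n,e^{-t}v_n)$ with $(a',t)\in[a_1,a]\times[0,\theta_n]$. By Lemma \ref{lem:corr}, all these models satisfy $\Phi(p_{\ell_n})\ge c$, and their $\av{|Y_1|^2}$ is at least that of the original model.

Enumerate as $g_1,g_2,\dots$ the functions $Q/2\pi+f$, where $Q\in\{0,1\}$ and $f$ is a real trigonometric polynomial of mean zero with rational coefficients. Let $g_1=1/2\pi$. Each $\Phi(g_j^\gamma)$ is monotone in $a'$ and in $t$, and takes values in $[0,1]$. Therefore the nonnegative function
$$
\sum_j2^{-j}\Big(\theta_n\,D\Phi(g_j^\gamma)+(a-a_1)\,\partial_a\Phi(g_j^\gamma)\Big)
$$
has average at most $2$ over the rectangle. Choose a point $(a_n,t_n)$ where it is at most $2$. From now on we work with this model. It satisfies
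\begin{equation}\label{good}
\Phi(p_{\ell_n})\ge c,\qquad\partial_a\Phi(p_{\ell_n})\le\frac4{a-a_1},\qquad\lim_{n\to\infty}D\Phi(g_j^\gamma)=0\quad\text{for all }j .
\end{equation}
Put $\zeta=e^{iY_0}=e^{i\phi(p_{\ell_n})}$. By \eqref{subg} we can pass to a subsequence along which $a_n\to a_*\ge a_1$ and $(\zeta,(Y_k)_{k\ne0})$ converges in finite-dimensional distributions, together with all moments. We write $\E$ for the limit. Then $\E\zeta\ge c$.

{\it Step 2: the constraints.} Let $w$ be a real trigonometric polynomial with $w(\pi)=0$, and define $w^\gamma$ by $w^\gamma\circ\gamma=\gamma'w$. Then $(w^\gamma)'\circ\gamma=w'+w\gamma''/\gamma'$, and
$$
\Big|\frac{\gamma''}{\gamma'}(x)\Big|=\frac{2r|\sin x|}{(1-r)^2+4r\cos^2(x/2)}\le|\tan(x/2)| .
$$
So $\|(w^\gamma)'\|_\infty$ is bounded uniformly in $\ell$. Moreover, $T_{w^\gamma}(\phi)=T_w(Y)$ and $\phi((w^\gamma g^\gamma)')=Y((wg)')$. We apply Lemma \ref{lem:ward} to $w^\gamma$ and $g_j^\gamma$. Only finitely many $Y_k$ occur, so by \eqref{good},
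$$
\E\Big[\zeta^Qe^{iY(f)}\big(-iY((wg)')-a_*T_w(Y)\big)\Big]=0,\qquad g=Q/2\pi+f .
$$
By continuity this holds for all real trigonometric polynomials $f$ of mean zero. By linearity it holds for $w=e^{ilx}-(-1)^l$, $l\ne0$. Differentiating in the coefficients of $f$ at $f=0$ gives \eqref{constr} with $a_*$ in place of $a$. Lemma \ref{lem:rigid} yields
\begin{equation}\label{conc}
\E\big[\zeta|Y_k|^2\big]=0,\qquad k\,\E|Y_k|^2=\E|Y_1|^2\qquad(k\ge1).
\end{equation}

{\it Step 3: the limit vanishes.} Let $F_J(\phi)=2\sum_{k=1}^Jk|Y_k|^2$. As quadratic forms, $F_J\le B$. By Lemma \ref{lem:corr}(a), replacing $A$ by $A+sF_J$ increases $\Phi(p_{\ell_n})$ by no more than replacing it by $A+sB$. Differentiating at $s=0$ gives
$$
\tfrac12\big(\av\zeta\av{F_J}-\av{\zeta F_J}\big)\le\partial_a\Phi(p_{\ell_n})\le\frac4{a-a_1}.
$$
In the limit $n\to\infty$, by \eqref{conc}, this becomes $cJ\,\E|Y_1|^2\le4/(a-a_1)$. Since $J$ is arbitrary, $\E|Y_1|^2=0$. By Step 1, $\av{|Y_1|^2}\to0$ also in the original model.\hfill\qed
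\medskip

{\bf End of the proof of Proposition \ref{prop:one}.} The coefficient $Y_1$ is the holomorphic derivative at the origin of the harmonic extension of $\phi\circ\gamma$ to the disc. Thus $Y_1=(1-r^2)\sum_{k\ge1}kr^{k-1}\phi_k$. Take $\ell=1/N$ with $N\ge1$. Rotation invariance gives
$$
\av{|Y_1|^2}=(1-r^2)^2\sum_{k\ge1}k^2r^{2k-2}\av{|\phi_k|^2}\ge K^{-1}\sum_{N/2<k\le N}\av{|\phi_k|^2}.
$$
Here $m/\ell=2\pi MN/\beta$. By Lemma \ref{lem:limit}, for every $\eta'>0$ there is a $\delta\in(0,1]$ such that the last sum is at most $\eta'$ whenever $1\le N\le\delta\beta$. In the original time variable,
$$
\av{(\phi(t)-\phi(0))^2}=4\sum_{k\ge1}\Big(1-\cos\frac{2\pi kt}\beta\Big)\av{|\phi_k|^2}.
$$
By Lemma \ref{lem:corr}(b), $\av{|\phi_k|^2}\le(ak+2\pi mk^2)^{-1}$. So the terms with $k\le\beta/(1+t)$ contribute at most $K$, and those with $k>\delta\beta/2$ contribute at most $K/\delta$. The remaining $k$ lie in at most $1+\log_2(1+t)$ blocks $(N/2,N]$ with $N=2^j\le\delta\beta$. Each block contributes at most $8\eta'$. As $\eta'$ is arbitrary, the proof of Proposition \ref{prop:one} is complete.\hfill\qed

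\begin{thebibliography}{99}
\bibitem{Bul} S.~A. Bulgadaev, Phase diagram of a dissipative quantum system, JETP Lett. {\bf 39}, 315 (1984).
\bibitem{CL} A.~O. Caldeira, A.~J. Leggett, Quantum tunnelling in a dissipative system, Ann. Phys. {\bf 149}, 374 (1983).
\bibitem{CIKL} S. Chakravarty, G.-L. Ingold, S. Kivelson, A. Luther, Onset of global phase coherence in Josephson-junction arrays: a dissipative phase transition, Phys. Rev. Lett. {\bf 56}, 2303 (1986).
\bibitem{CIKZ} S. Chakravarty, G.-L. Ingold, S. Kivelson, G. Zim\'anyi, Quantum statistical mechanics of an array of resistively shunted Josephson junctions, Phys. Rev. B {\bf 37}, 3283 (1988).
\bibitem{DLS} F.~J. Dyson, E.~H. Lieb, B. Simon, Phase transitions in quantum spin systems with isotropic and nonisotropic interactions, J. Stat. Phys. {\bf 18}, 335 (1978).
\bibitem{FvdZ} R. Fazio, H. van der Zant, Quantum phase transitions and vortex dynamics in superconducting networks, Phys. Rep. {\bf 355}, 235 (2001).
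\bibitem{Fisher86} M.~P.~A. Fisher, Quantum phase slips and superconductivity in granular films, Phys. Rev. Lett. {\bf 57}, 885 (1986).
\bibitem{Fisher87} M.~P.~A. Fisher, Dissipation and quantum fluctuations in granular superconductivity, Phys. Rev. B {\bf 36}, 1917 (1987).
\bibitem{FILS} J. Fr\"ohlich, R. Israel, E.~H. Lieb, B. Simon, Phase transitions and reflection positivity I, Commun. Math. Phys. {\bf 62}, 1 (1978).
\bibitem{FP} J. Fr\"ohlich, Y.~M. Park, Correlation inequalities and the thermodynamic limit for classical and quantum continuous systems, Commun. Math. Phys. {\bf 59}, 235 (1978).
\bibitem{FSS} J. Fr\"ohlich, B. Simon, T. Spencer, Infrared bounds, phase transitions and continuous symmetry breaking, Commun. Math. Phys. {\bf 50}, 79 (1976).
\bibitem{FZ} J. Fr\"ohlich, B. Zegarlinski, The phase transition in the discrete Gaussian chain with $1/r^2$ interaction energy, J. Stat. Phys. {\bf 63}, 455 (1991).
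\bibitem{Garban} C. Garban, Invisibility of the integers for the discrete Gaussian chain via a Caffarelli--Silvestre extension of the discrete fractional Laplacian, arXiv:2312.04536.
\bibitem{Ginibre} J. Ginibre, General formulation of Griffiths' inequalities, Commun. Math. Phys. {\bf 16}, 310 (1970).
\bibitem{GJ} J. Glimm, A. Jaffe, {\it Quantum Physics: A Functional Integral Point of View}, 2nd ed., Springer, 1987, Section 6.2.
\bibitem{Ishibashi} N. Ishibashi, The boundary and crosscap states in conformal field theories, Mod. Phys. Lett. A {\bf 4}, 251 (1989).
\bibitem{Janik} R.~A. Janik, Exceptional boundary states at $c=1$, Nucl. Phys. B {\bf 618}, 675 (2001).
\bibitem{KR} V.~G. Kac, A.~K. Raina, {\it Bombay Lectures on Highest Weight Representations of Infinite Dimensional Lie Algebras}, World Scientific, 1987.
\bibitem{Kahane} J.-P. Kahane, Sur le chaos multiplicatif, Ann. Sci. Math. Qu\'ebec {\bf 9}, 105 (1985).
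\bibitem{KP} A. Klein, J.~F. Perez, Localization in the ground state of a disordered array of quantum rotators, Commun. Math. Phys. {\bf 147}, 241 (1992).
\bibitem{MM} S. Marcantoni, M. Merkli, On spatial decoherence in many-body systems, arXiv preprint (September 2026).
\bibitem{Masuki} K. Masuki, H. Sudo, M. Oshikawa, Y. Ashida, Absence versus presence of dissipative quantum phase transition in Josephson junctions, Phys. Rev. Lett. {\bf 129}, 087001 (2022).
\bibitem{Orr} B.~G. Orr, H.~M. Jaeger, A.~M. Goldman, C.~G. Kuper, Global phase coherence in two-dimensional granular superconductors, Phys. Rev. Lett. {\bf 56}, 378 (1986).
\bibitem{Paris} N. Paris, L. Giacomelli, R. Daviet, C. Ciuti, N. Dupuis, C. Mora, Resilience of the quantum critical line in the Schmid transition, arXiv:2407.01699.
\bibitem{PK} L.~A. Pastur, B.~A. Khoruzhenko, Phase transitions in quantum models of rotators and ferroelectrics, Theor. Math. Phys. {\bf 73}, 1094 (1987).
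\bibitem{RSD} O. Regev, N. Stephens-Davidowitz, An inequality for Gaussians on lattices, SIAM J. Discrete Math. {\bf 31}, 749 (2017).
\bibitem{Schmid} A. Schmid, Diffusion and localization in a dissipative quantum system, Phys. Rev. Lett. {\bf 51}, 1506 (1983).
\bibitem{TTC} S. Tewari, J. Toner, S. Chakravarty, Floating phase in a dissipative Josephson junction array, Phys. Rev. B {\bf 72}, 060505 (2005).
\bibitem{Wag} K.-H. Wagenblast, A. van Otterlo, G. Sch\"on, G.~T. Zim\'anyi, New universality class at the superconductor-insulator transition, Phys. Rev. Lett. {\bf 78}, 1779 (1997).
\bibitem{Woj} J. Wojtkiewicz, Long range order in the ground state of quantum interacting rotors in two dimensions, Physica A {\bf 391}, 5918 (2012).
\end{thebibliography}

\end{document}
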